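\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\title{Sharp fluctuation estimates for Faber--Krahn minimizers on integer lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the subsets of $\Z^n$, $n\ge2$, that minimize the first Dirichlet eigenvalue among all subsets with $N$ vertices. We prove that, for large $N$, the deviation of every minimizer from a Euclidean ball is of exact order $\log^2N$. As a corollary, two minimizers differ by $O(N^{1-1/n}\log^2N)$ vertices after a translation, and no large lattice ball is a minimizer.
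\end{abstract}

\maketitle

\section{Introduction}

For an open set $U\subset\R^n$ of finite volume, let $\lambda_1(U)$ be the first Dirichlet eigenvalue of the Laplacian. Let $\omega_n$ be the volume of the unit ball $B_1$, and put $\mu=\lambda_1(B_1)$. The Faber--Krahn inequality says that balls minimize $\lambda_1$ at fixed volume. Its sharp stable form is due to Brasco, De Philippis and Velichkov.

\begin{thm}[\cite{BDV}]\label{thm:bdv}
There is $c=c(n)>0$ such that
\[
\vol(U)^{2/n}\lambda_1(U)-\omega_n^{2/n}\mu\ \ge\ c\,\inf_B\Big(\frac{\vol(U\triangle B)}{\vol(U)}\Big)^2,
\]
where $B$ runs over the balls with the same volume as $U$.
\end{thm}

This paper concerns the same problem on the lattice graph $\Z^n$, $n\geq2$. For a finite set $\Omega\subset\Z^n$, with cardinality $|\Omega|$, let
\[
\lambda(\Omega)=\min\Big\{\sum_{\{x,y\}:\,x\sim y}(f(x)-f(y))^2\ :\ \supp f\subset\Omega,\ \sum_xf(x)^2=1\Big\},\qquad m(N)=\min_{|\Omega|=N}\lambda(\Omega).
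\]
We call $\Omega$ a \emph{minimizer} if $\lambda(\Omega)=m(N)$, where $N=|\Omega|$. We define $R$ by $\omega_nR^n=N$.

Shlapentokh-Rothman \cite{SR} proved that rescaled minimizers in $\Z^2$ converge in measure to a disk. Cicalese, Kreutz, Leonardi and Morselli \cite{CKLM} obtained a rate in every dimension: after a translation, two minimizers differ by at most $CN^{1-\frac1{2n}}$ vertices. This corresponds to a mean displacement of the boundary of order $\sqrt R$. Cicalese, Kreutz and Mansoor \cite{CKM} bounded the diameter of minimizers and studied the analogous problem for the capacity. Feldman \cite{Fel} obtained the same square root rate, up to logarithms, for periodic elliptic operators on $\R^n$. For the edge perimeter in $\Z^2$, fluctuations of order $N^{3/4}$ do occur \cite{MPS}. For the eigenvalue, these works leave the true size of the fluctuations open.

We determine it for the following measure of deviation from a ball:
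\[
h(\Omega)=\inf\big\{h>0:\ B_{r-h}(z)\cap\Z^n\subset\Omega\subset B_{r+h}(z)\ \text{ for some } z\in\R^n,\ r>0\big\}.
\]

\begin{thm}\label{thm:upper}
There are $C,N_0$, depending only on $n$, such that for every minimizer $\Omega$ with $N\ge N_0$ vertices there is $z\in\R^n$ with
\[
B_{R-C\log^2N}(z)\cap\Z^n\subset\Omega\subset B_{R+C\log^2N}(z).
\]
\end{thm}

\begin{thm}\label{thm:lower}
There are $c,N_0>0$, depending only on $n$, such that every minimizer $\Omega$ with $N\ge N_0$ vertices satisfies $h(\Omega)\ge c\log^2N$.
\end{thm}

Our starting point is the method of Han and Hua \cite{HH} for Steklov eigenvalues on $\Z^n$. Since the lattice has no rotational symmetry, they replace each vertex by a unit cube, compare a lattice sum with a Euclidean integral, and symmetrize in $\R^n$. Related extensions are used in \cite{SR,CKLM}. Applied to the energy, such a transfer identifies the limiting ball. It makes a relative error $1/R$, however, so Theorem~\ref{thm:bdv} cannot give a displacement smaller than $\sqrt R$. We therefore transfer the \emph{first variation} of the energy as well. By rounding vector fields at random, we show that a minimizer is stationary in $\R^n$ up to a logarithmic error at each scale. An iteration in the spirit of Allard \cite{All} then gives Theorem~\ref{thm:upper}. The basic estimates in Section~\ref{sec:pre} are lattice versions of those of Alt and Caffarelli \cite{AC}.

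Theorem~\ref{thm:lower} comes from the $2n$ poles of the ball, where the boundary of $\Omega$ is a staircase of small slope $\theta$. Heuristically, a staircase has an excess energy $\theta\log(1/\theta)$ per unit area, as in the Read--Shockley law for grain boundaries \cite{RS}. It therefore pays to flatten the poles. We make this precise with a competitor that deletes a fixed number of steps. Facets of a different kind, in the pinned solutions of a lattice free boundary problem, were found by Feldman and Smart \cite{FS}.

Counting the vertices in a spherical shell, we obtain the following consequence.

\begin{cor}\label{cor}
Let $N\ge N_0$. Any two minimizers $\Omega,\Omega'$ with $N$ vertices satisfy
\[
\min_{y\in\Z^n}|\Omega\triangle(\Omega'+y)|\le CN^{1-\frac1n}\log^2N .
\]
No set of the form $B_r(z)\cap\Z^n$ with $N$ vertices is a minimizer.
\end{cor}

\begin{rem}
Sharpness is claimed for $h(\Omega)$ only. We do not decide whether the logarithm in Corollary~\ref{cor} is needed.
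\end{rem}

Section~\ref{sec:pre} collects the basic properties of minimizers. Theorems~\ref{thm:upper} and~\ref{thm:lower} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, respectively.

\section{Preliminaries}\label{sec:pre}

Throughout, $N$ is large and $o(\cdot)$ refers to $N\to\infty$. The constants $c,C>0$, and those implied by $\lesssim$, depend only on $n$. We write $x=(x',x_n)$, and $\delta\Omega$ for the set of vertices outside $\Omega$ that have a neighbour in $\Omega$.

For a function on $\Z^n$, $\nabla f$ is its difference along an edge and $\bar f$ is the mean of its values at the two ends. We put
\[
\Delta f(x)=\sum_{y\sim x}(f(y)-f(x)),\qquad D(f,g)=\sum_{\rm edges}\nabla f\,\nabla g,\qquad D(f)=D(f,f).
\]
Further, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\ell^2(\Z^n)$. We use the heat kernel bound $\|e^{t\Delta}f\|_\infty\lesssim t^{-n/4}\|f\|$ and the standard gradient estimate (see \cite{LL})
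\begin{equation}\label{eq:grad}
|\nabla f|(x)\lesssim r^{-1}\max_{B_r(x)}|f|+r\max_{B_r(x)}|\Delta f|,\qquad r\ge2 .
\end{equation}
Let $\hat f$ be the extension of $f$ that is constant on the unit cube centred at each vertex, and let $\tilde f$ be the multilinear interpolation. A computation in each cell gives $\int|\nabla\tilde f|^2\le D(f)$ and $\int|\tilde f-\hat f|^2\lesssim D(f)$.

Let $w_1$ be the radial solution of $\Delta w_1+\mu w_1=0$ on $\R^n$ that is positive in $B_1$ and has $|\nabla w_1|=1$ on $\partial B_1$. Rellich's identity reads $2\mu\int_{B_1}w_1^2=n\omega_n$.

Adding a neighbouring vertex to a connected set strictly lowers $\lambda$. Hence minimizers exist and are connected, and $m$ is strictly decreasing. We fix a minimizer $\Omega$ and write $\lambda=m(N)$. Let $u$ be the first eigenfunction, positive on $\Omega$ and zero elsewhere, with $\|u\|^2=R^{n+2}\int_{B_1}w_1^2$. Then $\nu=(\Delta+\lambda)u$ is nonnegative and supported on $\delta\Omega$. Set
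\[
Q(f)=D(f)-\lambda\|f\|^2 .
\]
Thus $Q(u)=0$, and $Q(f)\ge0$ whenever $|\supp f|\le N$. For finitely supported $g$ and any $\chi$, expanding the squares gives
\begin{equation}\label{eq:gs}
Q(\chi g)=-\langle\chi^2g,(\Delta+\lambda)g\rangle+\sum_{\{x,y\}:\,x\sim y}g(x)g(y)(\chi(x)-\chi(y))^2 .
\end{equation}

\begin{lem}\label{lem:asym}
We have $m(N)=(\mu+o(1))R^{-2}$. Moreover, $U=\{\tilde u>\sqrt R\}$ satisfies $\vol(U\triangle B_R(z))=o(R^n)$ for some $z$.
\end{lem}
\begin{proof}
The ball $B_{R-\sqrt n}$ contains at most $N$ vertices. Sampling its eigenfunction gives the upper bound for $m(N)$, and so $D(u)\lesssim R^n$. The function $\hat u$ is supported in $N$ unit cubes, so $\vol(U)\le N+CD(u)/R$ by Chebyshev's inequality. The function $(\tilde u-\sqrt R)_+\in H^1_0(U)$ has $L^2$ norm $(1+o(1))\|u\|$ and Dirichlet integral at most $D(u)$. Hence $\lambda_1(U)\le(1+o(1))m(N)$. Both assertions now follow from Theorem~\ref{thm:bdv}.
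\end{proof}

\begin{lem}\label{lem:lip}
We have $u\lesssim R$, $|\nabla u|\lesssim1$, and $u\ge c$ on $\Omega$. Also $m(N)-m(N+1)\ge cR^{-n-2}$.
\end{lem}
\begin{proof}
Let $\alpha=u(x)=\min_\Omega u$ and $b=\nu(y)=\max\nu$, so that $\alpha\le b$. With $t=b/4n$, the function $u-\alpha1_{\{x\}}+t1_{\{y\}}$ is supported on $N$ vertices. Therefore
\[
0\le-2tb+2n(t^2+\alpha^2)+2\alpha t,
\]
and $b\lesssim\alpha$. We have $\alpha|\delta\Omega|\le\sum\nu=\lambda\sum u\lesssim R^{n-1}$, while $|\delta\Omega|\gtrsim R^{n-1}$ by the isoperimetric inequality. So $b\lesssim1$.

Let $g=u(\cdot+e_i)-u$ and $f_\pm=(\pm g-b)_+$. Note that $|g(x)|\le b$ unless both $x$ and $x+e_i$ lie in $\Omega$. Hence each of $f=u,f_+,f_-$ satisfies $-\Delta f\le\lambda(f+b)$ on $\Z^n$. Duhamel's formula at time $1/2\lambda$ gives $\|f\|_\infty\lesssim R^{-n/2}\|f\|+b$. This proves the first two bounds.

Choose $i$ with $\|g\|^2\ge D(u)/n\gtrsim N$. Since $|g|\lesssim1$ and $\sum g=0$, we have $\sum f_\pm\ge cN-2bN$. If $b$ is small, then $\|f_\pm\|\gtrsim\sqrt N$, and so $D(f_\pm)\le\lambda(1+Cb)\|f_\pm\|^2$. The supports of $f_\pm$ are disjoint subsets of $\Omega$. Thus $m(\lfloor N/2\rfloor)\le(1+Cb)m(N)$, and Lemma~\ref{lem:asym} forces $b\ge c$. Consequently $\alpha\ge c$. Finally $Q(u+t1_{\{y\}})\le-cb^2$, which gives the last assertion.
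\end{proof}

\begin{lem}\label{lem:basic}
Let $1\le\ell\lesssim R$, and let $B_\ell$ be any ball of radius $\ell$.
\begin{enumerate}
\item[(a)] $|\{x\in\Omega\cap B_\ell:u(x)\le t\}|\lesssim t\ell^{n-1}$ for $t\ge1$. In particular, $\sum_{\Omega\cap B_\ell}1/u\lesssim\ell^{n-1}\log R$.
\item[(b)] $\max_{B_r(x)}u\ge cr$ for $x\in\Omega$ and $1\le r\le R$.
\item[(c)] The second differences of $u$ at $x$ are $O(1/(1+u(x)))$.
\end{enumerate}
\end{lem}
\begin{proof}
Lemma~\ref{lem:lip} holds for all large $N$, so $m(N-k)-m(N)\gtrsim kR^{-n-2}$ for $0\le k<N$. Suppose that $0\le\psi\le\min(u,c_0R)$ with $c_0$ small. Then $\|u-\psi\|\ge\|u\|/2$ and $Q(u-\psi)=Q(\psi)$. It follows that
\begin{equation}\label{eq:quasi}
|\{x\in\Omega:\psi(x)=u(x)\}|\lesssim Q(\psi).
\end{equation}

(a) We may assume $t\le\min(\ell,c_0R)$. Let $u_t=\min(u,t)$, and let $\zeta$ be a cutoff equal to $1$ on $B_\ell$ and supported in $B_{2\ell}$. Then
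\[
\sum\bar\zeta(\nabla u_t)^2\le\sum\bar\zeta\,\nabla u\nabla u_t=\lambda\langle u,\zeta u_t\rangle-\sum\bar u_t\nabla u\nabla\zeta\lesssim t\ell^{n-1}.
\]
So $D(\zeta u_t)\lesssim t\ell^{n-1}$, and we apply \eqref{eq:quasi} to $\zeta u_t$.

(b) Suppose that $u\le\theta r$ on $B_r(x)$, where $\theta$ is small and $r\ge r_0(n)$. Apply \eqref{eq:quasi} and \eqref{eq:gs} to $\psi=\zeta u$, for $n$ nested cutoffs between the radii $3r/4$ and $r$. Each step gains a factor $C\theta^2$, so $|\Omega\cap B_{3r/4}(x)|\lesssim\theta^{2n}r^n$. By the Lipschitz bound, $u\le C\theta^2r\le\theta r/2$ on $B_{r/2}(x)$. Iterating, we get $u(x)\le\theta r_0$. This contradicts $u(x)\ge c$ if $\theta$ is small.

(c) If $u(x)$ is large, apply \eqref{eq:grad} to $u(\cdot+e_i)-u$ with $r=cu(x)$. Otherwise use the Lipschitz bound.
\end{proof}

\begin{lem}\label{lem:conv}
With $z$ as in Lemma~\ref{lem:asym}, $\tilde u(z+Rx)/R-w_11_{B_1}\to0$ uniformly on $\R^n$, and $\Omega\subset B_{R+o(R)}(z)$.
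\end{lem}
\begin{proof}
The functions $\tilde u(z+Rx)/R$ are uniformly bounded and uniformly Lipschitz. By Lemma~\ref{lem:asym}, they tend to zero uniformly outside $B_1$. Any subsequential limit is nonnegative, has the $L^2$ norm of $w_11_{B_1}$, and has Rayleigh quotient at most $\mu$. So it equals $w_11_{B_1}$. The inclusion follows from Lemma~\ref{lem:basic}(b).
\end{proof}

\section{The proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We first deform $\Omega$ by translating a part of it. For $e\in\{\pm e_1,\dots,\pm e_n\}$, write $f_e=f(\cdot+e)$ and set
\[
J_e=u\nu_e-u_e\nu=u\Delta u_e-u_e\Delta u,\qquad V_e=(1_\Omega)_e-1_\Omega .
\]
Both functions are bounded and supported on $\Gamma_e=\Omega\triangle(\Omega-e)$. They satisfy
\begin{equation}\label{eq:odd}
J_{-e}=-J_e(\cdot-e),\qquad V_{-e}=-V_e(\cdot-e).
\end{equation}

\begin{lem}\label{lem:shift}
Let $\chi:\Z^n\to[0,1]$ take only the values $0$ and $1$ on $\Gamma_e$, and let $f=u+\chi(u_e-u)$. Then
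\[
|\supp f|=N+\langle\chi,V_e\rangle,\qquad Q(f)\le\langle\chi,J_e\rangle+CD_e(\chi),
\]
where $D_e(\chi)$ is the sum of $(\nabla\chi)^2$ over the edges inside $\Omega\cup(\Omega-e)$.
\end{lem}
\begin{proof}
The indicator of $\supp f$ is $1_\Omega+\chi V_e$. Let $g=u_e-u$. Since $u\nu=0$, the identity \eqref{eq:gs} gives
\[
Q(f)=-2\langle\chi,u_e\nu\rangle+\langle\chi^2,u_e\nu+u\nu_e\rangle+\sum g(x)g(y)(\chi(x)-\chi(y))^2 .
\]
Now use $\chi^2=\chi$ on $\Gamma_e$, and $|g|\lesssim1$.
\end{proof}

\begin{exa}
For the flat profile $u=a(x_n)_+$, with $\lambda=0$, we have $J_{e_n}+a^2V_{e_n}=0$. So the Lagrange multiplier of the volume constraint should be the square of the boundary slope of $u$.
\end{exa}

Lemma~\ref{lem:shift} requires $\chi$ to be an indicator only near the boundary, so we smooth it in the interior. Let $r(x)=\max(1,u(x)/C_0)$, with $C_0$ so large that $r=1$ on $\Gamma_e$ and $|\nabla r|\le1$. For $A\subset\Z^n$ and $\ell\ge1$, set
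\[
\chi_A=\big(1-\dist(\cdot,A)/r\big)_+\,\min\big(1,(2-r/\ell)_+\big).
\]
Then $\chi_A=1_A$ on $\Gamma_e$, and $|\nabla\chi_A|\lesssim1/r$. Call $x$ \emph{active} if $\chi_A$ is nonconstant on some edge at $x$. An active vertex has $r(x)\le2\ell+1$, and the closed ball of radius $r(x)+2$ about $x$ meets $A$. This ball also meets $A^c$, unless $r(x)\ge\ell-1$.

Suppose that $A$ is random, and that each $x$ is active with probability at most $\theta r(x)$. Suppose also that the active vertices in $\Omega\cup(\Omega-e)$ always lie in a fixed ball of radius $\ell'\lesssim R$. Then Lemma~\ref{lem:basic}(a) gives
\begin{equation}\label{eq:cost}
\mathbb E\,D_e(\chi_A)\lesssim\theta\,\ell'^{\,n-1}\log R .
\end{equation}

\begin{pro}\label{pro:mult}
Let $\gamma=\frac{n-2}{n-1}$. There is a number $\Lambda$, with $|\Lambda|\lesssim1$, that has the following property. If $f-u$ is supported in a ball of radius $R/4$ and $|\supp f|=N+k$ with $|k|\le cR^{n-1}$, then
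\[
Q(f)+\Lambda k\ge-C(1+|k|)^\gamma\log R .
\]
\end{pro}
\begin{proof}
Translate so that $|z|\le\sqrt n$. By Lemma~\ref{lem:conv}, $u\gtrsim R$ on $B_{3R/4}$. Let $L=\lfloor R/10n\rfloor$ and $K=\{0,\dots,L-1\}^{n-1}$. Given $1\le k\le cR^{n-1}$, put $\ell=\lceil k^{1/(n-1)}\rceil$, and take the first $k$ points of $\{0,\dots,\ell-1\}^{n-1}$ in lexicographic order. Translate this set by a uniform random vector modulo $L$, obtaining a subset of $K$. Then translate it in $\Z^{n-1}$ by an independent uniform vector of $K$.

The resulting set $S$ has $k$ points, and is a union of boundedly many boxes with sides at most $\ell$. Moreover $\mathbb P(x'\in S)=k\pi(x')$, where $\pi=|K|^{-2}1_K*1_K$ does not depend on $k$.

Let $A=S\times\Z$. If $c$ is small, then $\chi_A$ vanishes for $|x'|>R/4$ and on $B_{3R/4}$. So $\chi=\chi_A1_{\{x_n>0\}}$ is supported in $\{x_n\ge R/2\}$. Because of the second translation, \eqref{eq:cost} applies with $\theta=C\ell^{n-2}R^{1-n}$ and $\ell'=2R$. Telescoping along columns and using \eqref{eq:odd}, we find
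\[
\langle\chi,V_{\pm e_n}\rangle=\mp k,\qquad \mathbb E\langle\chi,J_{\pm e_n}\rangle=\pm k\Lambda_+,\qquad\text{where }\ \Lambda_+=\sum_{x_n>0}\pi(x')J_{e_n}(x)=O(1).
\]
Thus, for each $k$ of either sign with $|k|\le cR^{n-1}$, some modification of $u$ in $\{x_n\ge R/2\}$ changes the size of the support by exactly $k$ and has
\[
Q\le-\Lambda_+k+C(1+|k|)^\gamma\log R .
\]
The same holds in $\{x_n\le-R/2\}$ with a number $\Lambda_-$.

Since $Q(u)=0$, the form $Q$ is additive over modifications of $u$ whose supports are at distance more than $1$. Combine the two modifications, with opposite values of $k$ and with $|k|$ maximal. Minimality gives $|\Lambda_+-\Lambda_-|\lesssim R^{-1}\log R$. So both modifications satisfy their estimate with $\Lambda=\Lambda_+$. Finally, the support of $f-u$ is separated from one of the two half-spaces. Combine $f$ with the modification there that changes the size by $-k$, and use minimality again.
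\end{proof}

\begin{lem}\label{lem:stat}
Let $\varphi$ be $\ell^{-1}$-Lipschitz on $\R^n$ and supported in a ball of radius $\ell$, where $1\le\ell\lesssim R$. Then
\[
|\langle\varphi,J_e+\Lambda V_e\rangle|\lesssim\ell^{n-2}\log R .
\]
\end{lem}
\begin{proof}
We may assume that $0\le\varphi\le1$ and, using a partition of unity, that $\ell\le cR$. Let $A=\{\varphi>t\}$, with $t$ uniform in $(0,1)$. Then $\mathbb E\chi_A=\varphi$ on $\Gamma_e$, and \eqref{eq:cost} applies with $\theta=C/\ell$ and $\ell'=C\ell$. By Lemma~\ref{lem:basic}(a), $|\langle\chi_A,V_e\rangle|\lesssim\ell^{n-1}$. Lemma~\ref{lem:shift} and Proposition~\ref{pro:mult} give the lower bound after averaging over $t$. The upper bound is the lower bound for $-e$ and $\varphi(\cdot-e)$, by \eqref{eq:odd}.
\end{proof}

We now pass to $\R^n$. In the rest of this section we write $u$ for $\tilde u$, and $O=\{u>0\}$. For a vector field $X$ and a function $\eta$, define
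\begin{gather*}
\Theta(f,f)=2\nabla f\cdot DX\,\nabla f+(2\eta-\dv X)(|\nabla f|^2-\lambda f^2)+2f\,\nabla f\cdot\nabla\eta,\\
\mathcal F(X,\eta)=\int_O\big(\Theta(u,u)-\Lambda\dv X\big).
\end{gather*}

\begin{pro}\label{pro:stat}
Let $X,\eta$ be smooth on a ball $B^*$ containing the $2n$-neighbourhood of $O$, and let them vanish outside a ball $B_\ell$ with $1\le\ell\lesssim R$. Put $M=\ell+\max_{B_\ell}u$. If $|\nabla^iX|\le\ell^{-i}$ and $|\nabla^i\eta|\le M^{-1}\ell^{-i}$ on $B^*$ for $i\le2$, then $|\mathcal F(X,\eta)|\lesssim\ell^{n-2}\log R$.
\end{pro}
\begin{proof}
For any $\zeta$, testing the lattice equation with $\zeta u$ gives
\begin{equation}\label{eq:test}
\sum\big(\bar\zeta(\nabla u)^2+\bar u\,\nabla u\nabla\zeta\big)=\lambda\sum\zeta u^2 .
\end{equation}
Let $\varphi=X\cdot e$ with $e=e_i$. Extend it from $B^*$ to an $\ell^{-1}$-Lipschitz function supported in $B_{2\ell}$. Let $g=u_e-u$ and $\zeta=\varphi(\cdot-e)-\varphi$. Summation by parts and \eqref{eq:test} give
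\begin{align*}
\langle\varphi,J_e\rangle&=\sum\nabla\varphi\,(\bar g\nabla u-\bar u\nabla g)
=\sum\nabla\varphi\,\big(2\bar g\nabla u+\bar g\nabla g-\tfrac12\nabla(u_e^2-u^2)\big)\\
&=\sum\big(\nabla\varphi\,(2\bar g\nabla u+\bar g\nabla g)+\bar\zeta(\nabla u)^2\big)-\lambda\sum\zeta u^2 .
\end{align*}
Also $\langle\varphi,V_e\rangle=\sum_\Omega\zeta$. Summed over $i$, the quantities $\langle\varphi,J_e+\Lambda V_e\rangle$ thus form a Riemann sum for $\mathcal F(X,0)$, with the extra term $\bar g\nabla g\nabla\varphi$. Likewise, \eqref{eq:test} with $\zeta=2\eta$ says that a Riemann sum for $\mathcal F(0,\eta)$ vanishes.

By Lemmas~\ref{lem:lip} and~\ref{lem:basic}(c), in both cases the error in each cell near $O\cap B_\ell$, including the extra term, is $O(\ell^{-1}(1+u)^{-1}+\ell^{-2})$. These errors add up to $O(\ell^{n-2}\log R)$ by Lemma~\ref{lem:basic}(a). It remains to apply Lemma~\ref{lem:stat}.
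\end{proof}

Take $X$ proportional to $x-z$, and then $\eta$ constant. This yields $n\Lambda N=2\lambda\|u\|^2+o(R^n)$, so $\Lambda\to1$ by Rellich's identity. Put
\[
a=\sqrt\Lambda,\qquad\rho=\sqrt{\mu/\lambda},\qquad B=B_\rho(z),\qquad w(x)=a\rho\,w_1((x-z)/\rho),\qquad v=u-w,
\]
where we now choose $z$ to minimize $\int(u-w1_B)^2$. Then
\begin{equation}\label{eq:orth}
\int_Bv\,\partial_iw=0,\qquad 1\le i\le n .
\end{equation}
By Lemma~\ref{lem:conv}, $\rho=R+o(R)$, $u-w1_B=o(R)$ and $O\subset B_{\rho+o(R)}(z)$. We move the origin of $\R^n$ to $z$. Note that $|\nabla^iw|\lesssim R^{1-i}$, and that $|w|$ is comparable to $\dist(\cdot,\partial B)$ near $\partial B$. The function $\Pi=|\nabla w|^2-\lambda w^2-\Lambda$ vanishes on $\partial B$.

\begin{lem}\label{lem:id}
Let $\psi=X\cdot\nabla w+\eta w$ and $Z=\Pi X-2w\nabla\psi$. Then
\begin{equation}\label{eq:id}
\mathcal F(X,\eta)=\int_O\big(\Theta(v,v)-2v(\Delta+\lambda)\psi\big)+\int(1_O-1_B)\dv Z .
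\end{equation}
If $\partial_r\psi+\frac{n-1}\rho\psi=0$ on $\partial B$, then $\dv Z=0$ on $\partial B$.
\end{lem}
\begin{proof}
Polarize $\Theta$, so that $\Theta(u,u)=\Theta(v,v)+2\Theta(w,u)-\Theta(w,w)$. Since $(\Delta+\lambda)w=0$, integration by parts gives $\int\Theta(w,u)=-\int u(\Delta+\lambda)\psi$. Pointwise,
\[
\Theta(w,w)=2(\nabla\psi\cdot\nabla w-\lambda\psi w)-\dv\big((|\nabla w|^2-\lambda w^2)X\big).
\]
Substituting $u=v+w$, we obtain \eqref{eq:id} with $\int_O\dv Z$ as the last term. But $\int_B\dv Z=0$, because $Z=0$ on $\partial B$. On $\partial B$ we also have $\partial_r\Pi=-2(n-1)(\partial_rw)^2/\rho$. Hence $\dv Z=-2\partial_rw\,(\partial_r\psi+\frac{n-1}\rho\psi)$ there.
\end{proof}

We measure the distance to the ball at scale $s$ by
\[
P(s)=s^{-n}\sup_y\Big(\int_{(O\cup B)\cap B_s(y)}v^2+s\int_{(O\triangle B)\cap B_s(y)}|w|\Big).
\]
Suppose that $P(s)\le\varepsilon^2s^2$, with $\varepsilon$ small and fixed and $s$ large. The function $u-w1_B$ is Lipschitz, and is bounded in absolute value by $|v|1_{O\cup B}$. Together with Lemma~\ref{lem:basic}(b), this gives
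\begin{equation}\label{eq:sup}
|u-w1_B|\le\tau,\qquad B_{\rho-\tau}\subset O\subset B_{\rho+\tau},\qquad\text{where }\ \tau=C\varepsilon^{2/(n+2)}s .
\end{equation}
A covering argument then shows that, for every ball $B_\ell$ with $\ell\ge s$,
\begin{equation}\label{eq:cover}
\int_{(O\cup B)\cap B_\ell}v^2\lesssim\varepsilon^2s^2\ell^n,\qquad\int_{(O\triangle B)\cap B_\ell}|w|\lesssim\varepsilon^2s^2\ell^{n-1}.
\end{equation}

\begin{pro}\label{pro:imp}
There are $\varepsilon,\sigma,C_1>0$, depending only on $n$, such that if $C_1\log^2R\le s\le\sigma R$ and $P(s)\le\varepsilon^2s^2$, then $P(s/2)\le\varepsilon^2(s/2)^2$.
\end{pro}
\begin{proof}
We choose small constants $\delta_0,\delta,\varepsilon,\sigma$ in this order, and then $C_1$. In particular, we may assume $\tau\le\min(\delta_0,\delta)s/4$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:cacc}
E(\ell):=\sup_y\int_{O\cap B_\ell(y)}|\nabla v|^2\lesssim\varepsilon^2s^2\ell^{n-2}+\ell^{n-1}\log R,\qquad s\le\ell\lesssim R .
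\end{equation}
By covering, it suffices to treat $\ell\le cR$. Let $\Sigma=\{||x|-\rho|<\delta_0\ell\}$. The lattice values of $v$ satisfy $(\Delta+\lambda)v=O(R^{-3})$ in $\Omega$. Their interpolation differs from $v$ by $O(1/R)$, and so does its gradient. Hence the lattice Caccioppoli inequality and \eqref{eq:cover} give
\begin{equation}\label{eq:int}
\int_{(O\setminus\Sigma)\cap B_{2\ell}(y)}|\nabla v|^2\le C(\delta_0)\big(\varepsilon^2s^2\ell^{n-2}+\ell^nR^{-2}\big).
\end{equation}

Suppose that $B_\ell(y)$ meets $\Sigma$. Let $\zeta$ be a cutoff equal to $1$ on $B_\ell(y)$ and supported in $B_{2\ell}(y)$. Take $X=\zeta^2w\nabla w$ and $\eta=-\zeta^2|\nabla w|^2$, so that $\psi=0$. Proposition~\ref{pro:stat} gives $|\mathcal F|\lesssim\ell^{n-1}\log R$. On $B_{2\ell}(y)$ we have $|\nabla w|\ge\frac12$, $|\dv Z|\lesssim|w|/R$ and $DX=\zeta^2\nabla w\otimes\nabla w+O(|w|/\ell)$. Therefore
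\[
-\Theta(v,v)\ge\zeta^2|\nabla w|^2|\nabla v|^2-C\big(\ell^{-1}|w||\nabla v|^2+\ell^{-1}|v||\nabla v|+\ell^{-2}v^2\big).
\]
We insert this in \eqref{eq:id}. We use $|w|\lesssim\delta_0\ell$ on $\Sigma$, the bound \eqref{eq:int} off $\Sigma$, and \eqref{eq:cover}. Since $E(2\ell)\lesssim E(\ell)$, the result is
\[
E(\ell)\le C\delta_0E(\ell)+C(\delta_0)\big(\varepsilon^2s^2\ell^{n-2}+\ell^{n-1}\log R\big).
\]
Fixing $\delta_0$ small proves \eqref{eq:cacc}.

\emph{Step 2.} Let $t=\delta s$, $B'=B_{\rho-4t}$ and $B^*=B_{\rho+t}$. Let $\phi_t$ be a radial mollifier supported in $B_t$. We claim that
\begin{equation}\label{eq:moll}
|v*\phi_t|\le\mathcal E:=C_\delta\big(\varepsilon^2s+\log^2R+\omega s\big)\quad\text{on }B',
\end{equation}
where $\omega$ denotes a quantity that tends to $0$ with $\sigma$.

Let $\mathcal G$ be the Green function of $-\Delta$ on $B$ with the Robin condition of Lemma~\ref{lem:id}. Then $\mathcal G(x,y)=\rho^{2-n}\mathcal G_1(x/\rho,y/\rho)$, and expansion in spherical harmonics gives the symmetric kernel
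\[
\mathcal G_1(x,y)=\mathcal N(x-y)+\mathcal N\Big(|y|x-\frac y{|y|}\Big)-n\int_0^1\xi^{n-2}\mathcal N\Big(\xi|y|x-\frac y{|y|}\Big)d\xi+\text{const},
\]
where $\mathcal N$ is the fundamental solution. If $|x|\le1+t'$, $|y|\le1-3t'$ and $0\le\xi\le1$, then $|\xi|y|x-y/|y||\ge\max(2t',|x-y|/4)$.

Fix $y\in B'$. Put $\psi(x)=\int\mathcal G(x,y')\phi_t(y'-y)\,dy'$ and $d=s+|x-y|$. The formula shows that $\psi$ is smooth on $B^*$, and that on $B^*$
\[
-\Delta\psi=\phi_t(\cdot-y),\qquad|\nabla^i\psi|\le C_\delta d^{2-n-i}\ \ (1\le i\le3),\qquad|\psi|\le C_\delta Rd^{1-n}.
\]
We use \eqref{eq:id} with
\[
(X,\eta)=\frac{\psi}{|\nabla w|^2+w^2/R^2}\,\big(\nabla w,\ w/R^2\big),
\]
for which $X\cdot\nabla w+\eta w=\psi$. The denominator is bounded below on $B^*$.

Let $\ell_j=2^js$, and let $\zeta_j$ be cutoffs equal to $1$ on $B_{\ell_j}(y)$ and supported in $B_{2\ell_j}(y)$. Then $\psi$ is the sum of the $O(\log R)$ functions $\zeta_j(\psi-c_j)-\zeta_{j-1}(\psi-c_{j-1})$. Here $\zeta_{-1}=0$, and $c_j$ is a value of $\psi$ at distance comparable to $\ell_j$ from $y$. For the last index we take $\zeta_j=1$ on $B^*$ and $c_j=0$. The $j$-th piece has $i$-th derivatives at most $C_\delta\ell_j^{2-n-i}$ for $0\le i\le2$. Applying Proposition~\ref{pro:stat} to each piece, we get $|\mathcal F(X,\eta)|\le C_\delta\log^2R$.

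Next, $|\Theta(v,v)|\le C_\delta d^{1-n}(|\nabla v|^2+R^{-2}v^2)$. In the shell $||x|-\rho|\le\tau$ we have $|\nabla\dv Z|\le C_\delta d^{-n}$. Since $\dv Z$ vanishes on $\partial B$, it follows that $|\dv Z|\le C_\delta|w|d^{-n}$ on $O\triangle B$. Summing \eqref{eq:cover} and \eqref{eq:cacc} over the scales $\ell_j$, we obtain from \eqref{eq:id}
\[
\Big|v*\phi_t(y)-\lambda\int_Ov\psi\Big|\le C_\delta(\varepsilon^2s+\log^2R).
\]

Define $Kf=\lambda\int_B\mathcal G(\cdot,y')f(y')\,dy'$ and $Y=Kv$, so that $\lambda\int_Bv\psi=Y*\phi_t(y)$. We have $|v|\lesssim s$ on $O\cup B$, and the functions $\mathcal G_1(x,\cdot)1_{B_1}$, $x\in\overline{B_1}$, form a compact subset of $L^1$. Together with the bound on $|\psi|$, this shows that each of the following replacements makes an error at most $C_\delta\omega s$:
\begin{itemize}
\item $O$ by $B$ in the last integral;
\item $Y*\phi_t$ by $Y$ on $B'$;
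\item $Kv$ by $K(1_{B'}\,v*\phi_t)$, and $K(1_{B'}Y)$ by $KY$, on $B$.
\end{itemize}
The first two give $v*\phi_t=Y+O(\mathcal E)$ on $B'$. The third then gives $Y-KY=O(\mathcal E)$ on $B$.

Up to scaling, $K$ is a fixed compact operator on $C(\overline B)$. The kernel of $I-K$ consists of the solutions of $(\Delta+\lambda)f=0$ that satisfy the Robin condition. Let $f_i(r)$ be the radial factor of a regular solution of angular degree $i$. The function $f_0=w$ does not satisfy the condition, and $f_1=-\partial_rw$ does. By Sturm comparison, $f_i'(\rho)/f_i(\rho)$ increases strictly with $i\ge1$. So the kernel is spanned by $\partial_1w,\dots,\partial_nw$. By \eqref{eq:orth} and the symmetry of $K$, the function $Y$ is orthogonal to this kernel. The Fredholm alternative gives $|Y|\lesssim\mathcal E$, and \eqref{eq:moll} follows.

\emph{Step 3.} Fix any $y$. By \eqref{eq:moll} and the Poincar\'e inequality,
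\begin{equation}\label{eq:in}
\int_{B'\cap B_{2s}(y)}v^2\lesssim t^2E(3s)+s^n\mathcal E^2 .
\end{equation}
Consider a radial segment from a radius $r_0\in[\rho-5t,\rho-4t]$ to the radius $\rho+t$. Let $I$ be the integral of $|\nabla v|^2$ over its part in $O$, and let $r_1$ be the first zero of $u$ on it. Up to $r_1$ we have $|v|\le A:=|v(r_0)|+C\sqrt{tI}$. In particular $|w(r_1)|\le A$. Hence the interval between $r_1$ and $\rho$ has length $O(A)$, and $|w|\le A$ on it.

Beyond $r_1$, the set $\{u>0\}$ consists of intervals at whose ends $u$ vanishes. On each of them, $\int\partial_rv=-\int\partial_rw$ is at least $c$ times the length. By the Cauchy--Schwarz inequality their total length is $O(I)$. On them $|v|+|w|\lesssim t$. So along the segment
\[
\int_{O\cup B}v^2+s\int_{O\triangle B}|w|\lesssim s\big(v(r_0)^2+tI\big).
\]
Average over $r_0$, and integrate over the directions of the segments that meet $B_{s/2}(y)$. With \eqref{eq:in} and \eqref{eq:cacc}, we get
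\[
P(s/2)\lesssim\delta s^{2-n}E(3s)+\delta^{-1}\mathcal E^2\lesssim\delta(\varepsilon^2s^2+s\log R)+\delta^{-1}\mathcal E^2 .
\]
Choosing $\delta,\varepsilon,\sigma$ small and $C_1$ large, in this order, makes $P(s/2)$ at most $\varepsilon^2s^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:conv}, $P(\sigma R)=o(R^2)$. So Proposition~\ref{pro:imp} can be iterated from $s=\sigma R$ until $s$ is comparable to $\log^2R$. Then \eqref{eq:sup} gives
\begin{equation}\label{eq:final}
|u-w1_B|\lesssim\log^2R,\qquad B_{\rho-C\log^2R}(z)\cap\Z^n\subset\Omega\subset B_{\rho+C\log^2R}(z).
\end{equation}
Counting vertices, we conclude that $|\rho-R|\lesssim\log^2R$.
\end{proof}

\section{The proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We return to functions on $\Z^n$. The first lemma comes from the discrete Steiner symmetrization used in \cite{SR,CKLM}.

\begin{lem}\label{lem:uni}
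On every lattice line parallel to a coordinate axis, the superlevel sets of $u$ are intervals.
\end{lem}
\begin{proof}
On all lines in a given direction, place the values of $u$ in decreasing order at the positions $0,1,-1,2,-2,\dots$. By the Hardy--Littlewood inequality, the energy of the edges between different lines does not increase. Along one line,
\[
\sum(\nabla u)^2=2\iint_{0<s<t<\max u}n(s,t)\,ds\,dt,
\]
where $n(s,t)$ counts the edges with one value at most $s$ and the other greater than $t$. The two outermost edges leaving $\{u>t\}$ show that $n(s,t)\ge(2-|\{s<u\le t\}|)_+$. Equality holds after the rearrangement. By minimality, it holds almost everywhere for $u$. Taking $s$ close to $t$, we see that exactly two edges leave $\{u>t\}$.
\end{proof}

Let $H=\log^2R$ and $e=e_n$. Place the origin at a vertex within distance $\sqrt n$ of the lowest point of $B$. In the cylinder $\mathcal C=\{|x'|\le R^{3/5},\ x_n\le R^{3/5}\}$, consider
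\[
F=x_n-\frac ua,\qquad F_0=\frac{|x'|^2-(n-1)x_n^2}{2\rho},\qquad Y=F-F_0 .
\]
Note that $F=x_n$ is an integer outside $\Omega$, and that $\Delta F_0=0$. Taylor's formula gives $x_n-w/a=F_0+O(1)$ on $(\Omega\cup\delta\Omega)\cap\mathcal C$. So \eqref{eq:final} and \eqref{eq:grad} yield
\begin{equation}\label{eq:Y}
\begin{gathered}
|Y|\lesssim H\ \text{ on }(\Omega\cup\delta\Omega)\cap\mathcal C,\qquad|\Delta Y|\lesssim R^{-7/5}\ \text{ on }\Omega\cap\mathcal C,\\
|\nabla Y|\lesssim H/x_n\ \text{ if }x_n\ge R^{1/4}\text{ and }|x|\le\tfrac12R^{3/5}.
\end{gathered}
\end{equation}
Each column of $\mathcal C$ continues into the region where $u\gtrsim R$. So by Lemma~\ref{lem:uni}, $u$ is nondecreasing in $x_n$ on $\mathcal C$. In particular, $\Omega$ is given in $\mathcal C$ by $x_n>f(x')$, where $f$ is integer valued and $f=|x'|^2/2\rho+O(H)$.

We fix an integer $q\ge1$ and a number $0<\kappa<1/20$, to be chosen at the end. The constants $c,C$ do not depend on them, but the terms $o(\cdot)$ may. Let $T=\lfloor R^{1/2-2\kappa}\rfloor$. We write $\sum'$ for a sum over the edges in $\mathcal C\cap\{x_n<T\}$ that meet $\Omega$, and $D_T$ for the Dirichlet form of the half-space $\{x_n\ge T\}$. In this half-space, set
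\[
G_0=\frac{|x'|^2+(x_n-T)(x_n-T+1)-(n-1)T^2}{2\rho},\qquad G=G_0+Y .
\]
Then $G=F$ on $\{x_n=T\}$. For integers $j\in[R^\kappa,R^{2\kappa}]$, put
\[
\ell_j=\sqrt{jR},\qquad\chi_j=\min\big(q,(j-F)_+\big),\qquad\chi_j^*=\min\big(q,(j-G)_+\big).
\]
The function $\chi_j^*$ vanishes in $\mathcal C$ for $|x|\ge2\ell_j$, and we extend it by zero.

The next lemma compares $u$ with a function in which the $q$ steps between the heights $j-q$ and $j$ are deleted.

\begin{lem}\label{lem:del}
For each such $j$,
\[
{\sum}'(\nabla\chi_j)^2\le2D_T(Y,\chi_j^*)+C(q^\gamma+q^2\kappa)\,\ell_j^{n-2}\log R .
\]
\end{lem}
\begin{proof}
Write $\ell=\ell_j$, $F^+=(F-j)_+$, $F^-=(j-q-F)_+$ and $F^\flat=F^-(\cdot-qe)$. Then $F=j+F^+-F^--\chi_j$. We construct a competitor $U=a(x_n-F')$.

\emph{Below the height $T$.} In the box $\mathcal D=\{|x'|\le3\ell,\ -T\le x_n<T\}$, let $F'=j+F^+-F^\flat$. Since $u$ is nondecreasing in $x_n$,
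\begin{equation}\label{eq:flat}
F^\flat\le(j-F)_+=F^-+\chi_j ,
\end{equation}
and $U$ is the median of the three numbers $u(x-qe)$, $a(x_n-j)$ and $u(x)$. By \eqref{eq:Y}, $U=u$ for $|x'|\ge2\ell$. We set $U=u$ at all other points below the height $T$. The column over $x'$ loses exactly $\min(q,(j-f(x'))_+)$ vertices. We denote the total loss by $-k$, so that $0\le-k\lesssim q\ell^{n-1}$.

If $g_1,g_2\ge0$ have disjoint supports, then on an edge $\{x,y\}$
\[
(\nabla(g_1-g_2))^2=(\nabla g_1)^2+(\nabla g_2)^2+2g_1(x)g_2(y)+2g_1(y)g_2(x).
\]
Apply this to $F'-j$ and to $F-j$, and use \eqref{eq:flat}. As $\nabla F^-\nabla\chi_j\ge0$, we find that on every edge of $\mathcal D$
\[
(\nabla F')^2-(\nabla F)^2\le(\nabla F^\flat)^2-(\nabla F^-)^2-(\nabla\chi_j)^2 .
\]
We sum this over $\mathcal D$. The function $F^\flat$ is a vertical translate of $F^-$, and $F^-=j-q-x_n$ near and below the bottom of $\mathcal D$. So the first two terms contribute at most $q$ per column. The edges that do not meet $\Omega$ contribute exactly $q-\min(q,(j-f(x'))_+)$ to $\sum(\nabla\chi_j)^2$ in the column over $x'$. Hence
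\begin{equation}\label{eq:below}
\sum_{\mathcal D}\big((\nabla F')^2-(\nabla F)^2\big)+k\le-{\sum}'(\nabla\chi_j)^2 .
\end{equation}

\emph{Above the height $T$.} By \eqref{eq:Y}, $|\nabla F|\lesssim R^{-1/2+3\kappa}$ for $|x'|\le3\ell$ and $|x_n-T|\le q+1$. The trace $g=\chi_j(\cdot,T)$ has values in $[0,q]$ and is supported in $\{|x'|\le2\ell\}$. By Lemma~\ref{lem:uni}, its total variation on each coordinate line is at most $2q$. Thus, for $l<n$ and $i\ge1$,
\[
\|g(\cdot+ie_l)-g\|^2\lesssim q^2\ell^{n-2}\min\big(i^2R^{-1/2+3\kappa},\,i,\,\ell\big).
\]
By Plancherel's formula, the bounded harmonic extension of $g$ to the half-space has energy at most
\[
C\sum_{l<n}\sum_{i\ge1}i^{-2}\|g(\cdot+ie_l)-g\|^2\lesssim q^2\kappa\,\ell^{n-2}\log R .
\]
Multiplying it by a cutoff, we get an extension $\chi$ of $g$ that has values in $[0,q]$, is supported in $B_{6\ell}$, and satisfies the same energy bound. We put $F'=F+\chi$ for $x_n\ge T$. This does not change the support, since $u\gtrsim T$ on $\supp\chi$.

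The edges in the half-space contribute $2D_T(F,\chi)+D_T(\chi,\chi)$ to $\sum((\nabla F')^2-(\nabla F)^2)$. The function $F_0$ is harmonic, and its vertical differences at the height $T$ are $O(T/R)$. So
\[
D_T(F_0,\chi)=O(q\ell^{n-1}T/R)=o(\ell^{n-2}).
\]
The function $\chi-\chi_j^*$ vanishes at the height $T$. So by \eqref{eq:Y},
\[
D_T(Y,\chi-\chi_j^*)=O(q\ell^nR^{-7/5})=o(\ell^{n-2}).
\]

\emph{Conclusion.} At the height $T-1$ we have $F'=F+\chi_j+F^--F^\flat$. So $|\nabla F'|\lesssim qR^{-1/2+3\kappa}$ on the $O(\ell^{n-1})$ modified edges between the heights $T-1$ and $T$. These edges contribute $o(\ell^{n-2})$. Also $\lambda(\|u\|^2-\|U\|^2)=O(q\ell^{n+1}R^{-2})=o(\ell^{n-2})$. Since $x_n$ is harmonic and $\Lambda=a^2$,
\[
Q(U)+\Lambda k=a^2\Big(\sum\big((\nabla F')^2-(\nabla F)^2\big)+k\Big)+o(\ell^{n-2}).
\]
By Proposition~\ref{pro:mult}, the left side is at least $-Cq^\gamma\ell^{n-2}\log R$. Combining this with \eqref{eq:below} and the estimates above $T$ gives the assertion.
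\end{proof}

We shall sum these inequalities with the weights
\[
p(t)=R^{1-n/2}t^{-n/2}\zeta(t).
\]
Here $0\le\zeta\le1$ is smooth, is supported in $[R^\kappa,R^{2\kappa}]$, equals $1$ on $[2R^\kappa,R^{2\kappa}/2]$, and satisfies $|\zeta^{(i)}(t)|\lesssim t^{-i}$. Note that
\begin{equation}\label{eq:p}
\sum_jp(j)\ell_j^{n-2}=\sum_j\frac{\zeta(j)}j\lesssim\kappa\log R .
\end{equation}
The energy of the steps is bounded below by the device of Modica and Mortola \cite{MM}, with Hardy's inequality supplying the potential term.

\begin{lem}\label{lem:gain}
We have $\sum_jp(j)\sum'(\nabla\chi_j)^2\ge cq\kappa\log^2R$.
\end{lem}
\begin{proof}
Let $t\in[4R^\kappa,R^{2\kappa}/6]$ be a power of $2$. Let $E_t$ be the part of $\sum'(\nabla F)^2$ that lies over the annulus $\{t\le|x'|^2/2\rho<2t\}$. On these edges, $F\in[t-CH,2t+CH]$.

Write $\chi_j=\sum_{j-q<i\le j}\chi^{(i)}$ with $\chi^{(i)}=\min(1,(i-F)_+)$. On any edge, all the $\nabla\chi^{(i)}$ have the same sign, and their sum over $i\in\Z$ is $-\nabla F$. Only $O(1)$ of them are nonzero, because $|\nabla F|\lesssim1$. Therefore
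\[
\sum_jp(j){\sum}'(\nabla\chi_j)^2\gtrsim q\sum_tR^{1-n/2}t^{-n/2}E_t .
\]
There are at least $c\kappa\log R$ values of $t$. So it suffices to show that $E_t\gtrsim t(Rt)^{n/2-1}\log R$.

Let $d(s)=\dist(s,\Z)$ and $W(s)=\int_0^sd$. In each column, $F$ is an integer at the height $f(x')$, and $|f(x')|\le R^{1/4}/2$. By Hardy's inequality, the sum of $d(F)^2/x_n^2$ over the vertices above the annulus with $R^{1/4}\le x_n<T$ is at most $CE_t$. On a horizontal edge at such a vertex,
\[
\frac{|\nabla W(F)|}{x_n}\le\frac{|\nabla F|\,(d(F)+|\nabla F|)}{x_n}\lesssim(\nabla F)^2+\frac{d(F)^2}{x_n^2}.
\]
At each of these heights, at least $c(Rt)^{n/2-1}$ disjoint segments parallel to $e_1$ cross the annulus. Along each of them, $F$ increases by at least $t/2$, and so $W(F)$ increases by at least $ct$. Summing $1/x_n$ over $R^{1/4}\le x_n<T$ gives the required bound.
\end{proof}

\begin{lem}\label{lem:flux}
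Let $\mathcal A=\{x_n\ge T,\ |x|\le3R^{1/2+\kappa}\}$. For every constant $b$,
\[
\sum_jp(j)D_T(Y,\chi_j^*)\le Cq\max_{\mathcal A}|Y-b|+o(1).
\]
\end{lem}
\begin{proof}
The left side equals $D_T(Y,\Phi(G))$, where $\Phi(t)=\sum_jp(j)\min(q,(j-t)_+)$. Let $\Phi_0(t)=q\int_t^\infty p$. On each edge, write $\nabla\Phi(G)=-\alpha\nabla G$ and $\nabla\Phi_0(G_0)=-\alpha_0\nabla G_0$, where $\alpha,\alpha_0\ge0$ are mean values of $-\Phi'$ and $-\Phi_0'$. Both vanish unless $\sqrt R\le|x|\le3R^{1/2+\kappa}$. Since $|G-G_0|\lesssim H$, we have $|\alpha-\alpha_0|\lesssim qHR^{1-\kappa}|x|^{-n}$. Dropping the term $-\alpha(\nabla Y)^2$, we get
\[
\nabla Y\,\nabla\Phi(G)\le\nabla Y\,\nabla\Phi_0(G_0)+|\alpha-\alpha_0|\,|\nabla Y|\,|\nabla G_0| .
\]
By \eqref{eq:Y}, the last terms add up to at most $CqH^2R^{-\kappa}\sum_{\mathcal A}|x|^{1-n}x_n^{-1}=o(1)$.

The function $\Phi_0(G_0)$ is symmetric about the plane $x_n=T-\frac12$. So summation by parts has no boundary term:
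\[
D_T(Y,\Phi_0(G_0))=-\sum_{x_n\ge T}(Y-b)\,\Delta[\Phi_0(G_0)] .
\]
The Euclidean Laplacian of $\Phi_0(G_0)$ is
\[
-\frac q\rho\Big(2\big(G_0+O(T^2/R)\big)p'(G_0)+np(G_0)\Big),\qquad\text{and}\qquad2tp'+np=2R^{1-n/2}t^{1-n/2}\zeta' .
\]
Its main part is $O(q|x|^{-n})$, and is supported in the two dyadic shells where $\zeta'\ne0$. The remainder is $O(qR^{-\kappa}|x|^{-n})$. The lattice Laplacian differs from the Euclidean one by $O(q|x|^{-n-2})$. Hence $\sum|\Delta[\Phi_0(G_0)]|\lesssim q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By \eqref{eq:p} and Lemmas~\ref{lem:del}, \ref{lem:gain} and~\ref{lem:flux},
\[
cq\kappa H\le Cq\max_{\mathcal A}|Y-b|+C(q^\gamma+q^2\kappa)\kappa H+o(1).
\]
Since $\gamma<1$, we can fix $q$ with $Cq^\gamma\le cq/4$. We then fix $\kappa$ with $Cq\kappa\le c/4$. Both depend only on $n$, and we obtain
\begin{equation}\label{eq:osc}
\max_{\mathcal A}|Y-b|\gtrsim H\qquad\text{for every }b\in\R .
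\end{equation}

Suppose now that $B_{r-h}(z^*)\cap\Z^n\subset\Omega\subset B_{r+h}(z^*)$ with $h\le H$. By \eqref{eq:final}, $|z^*-z|+|r-\rho|\lesssim H$. So in $\mathcal C$ the sphere $\partial B_r(z^*)$ is the graph $x_n=|x'|^2/2\rho+b+O(1)$, for a constant $b=O(H)$. Since $F=x_n$ on $\delta\Omega$, we get $|Y-b|\lesssim h+1$ on $\delta\Omega\cap\mathcal C$.

Let $L=R^{3/5}$ and $y=x_n+CH$, with $C$ such that $y\ge0$ on $(\Omega\cup\delta\Omega)\cap\mathcal C$. The function
\[
\beta=\frac{|x'|^2+n(2Ly-y^2)}{L^2}
\]
is nonnegative on this set. It is at least $\frac12$ at the vertices of this set that have a neighbour outside $\mathcal C$, and $\Delta\beta=-2R^{-6/5}$. By \eqref{eq:Y} and the maximum principle, $|Y-b|\lesssim h+1+H\beta$ on $\Omega\cap\mathcal C$. On $\mathcal A$ we have $\beta\lesssim R^{\kappa-1/10}$, so $H\beta=o(1)$ there. Comparing with \eqref{eq:osc}, we conclude that $h\gtrsim H=\log^2R$.
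\end{proof}

\end{document}
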